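\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\PP{\mathbb P}\def\DD{\mathbb D}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cZ{\mathcal Z}
\def\ft{\mathfrak t}\def\fa{\mathfrak a}\def\bE{\mathbf E}\def\bH{\mathbf H}
\def\e{\varepsilon}\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\DF}{DF}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Scal}{Scal}

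\begin{document}

\title{Scalar curvature and uniform K-stability on Sasaki manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the uniform Yau--Tian--Donaldson conjecture for all compact Sasaki manifolds. A Sasaki metric with constant scalar curvature (cscs) exists if and only if the polarized cone is uniformly K-polystable, and an extremal one exists if and only if the cone is relatively uniformly K-stable. No assumption is made on the Reeb vector field or on the Reeb cone. We also determine the best constant in He's properness criterion: the coercivity threshold of the $\cK$-energy equals the K-stability threshold, whatever its sign, and it is continuous on the Reeb cone. The proof has two parts. The first compares the $\cK$-energies of nearby Reeb fields, uniformly over all potentials. The second approximates rays on an orbifold by test configurations without increasing the slope of the entropy.
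\end{abstract}

\maketitle

\section{Introduction}

The cone over a compact Sasaki manifold is an affine variety, polarized by the Reeb vector field. Collins and Sz\'ekelyhidi \cite{CS} defined K-stability for such cones and showed that a cscs metric forces K-semistability. On the analytic side, W. He \cite{He} adapted the work of Chen--Cheng \cite{CC} to prove that a cscs metric exists if and only if the $\cK$-energy is reduced proper. He--Li \cite{HL} extended this to extremal metrics. Properness is a condition on an infinite dimensional space of metrics. In this paper we replace it by a condition on the coordinate ring of the cone.

\begin{thm}\label{main}
Let $M$ be a compact Sasaki manifold with cone $X$ and Reeb field $\xi$. Let $T$ be a maximal compact torus of automorphisms of $(X,\xi)$. Among the Sasaki structures induced by transverse K\"ahler potentials,
\begin{enumerate}
\item there is an extremal one if and only if $(X,\xi)$ is uniformly K-stable relative to $T$;
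\item there is a cscs one if and only if $(X,\xi)$ is uniformly K-polystable.
\end{enumerate}
\end{thm}

Stability is tested on the test configurations of \cite{CS}; the definitions are in Section 2. According to J. Liu \cite{Liu}, the statement without uniformity already fails for polarized manifolds, that is, for regular $\xi$.

Theorem \ref{main} comes from a quantitative result. Let $T$ be any compact torus of automorphisms whose Lie algebra $\ft$ contains $\xi$, and let $\ft_+\subset\ft$ be the Reeb cone. On the space $\cH^T$ of invariant potentials we have the modified $\cK$-energy $\cK$ and the $J$-functional modulo $T^\C$, denoted $J_T$. A test configuration $F$ has a relative Donaldson--Futaki invariant $\DF_T(F)$ and a norm $\|F\|$. Put
\begin{align*}
\sigma(\xi)&=\sup\{s\in\R:\ \cK-sJ_T\text{ is bounded below on }\cH^T\},\\
\kappa(\xi)&=\sup\{s\in\R:\ \DF_T(F)\ge s\|F\|\text{ for all }F\}.
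\end{align*}

\begin{thm}\label{threshold}
We have $\sigma(\xi)=\kappa(\xi)$ for every $\xi\in\ft_+$. This common value is a continuous function $\ft_+\to(-\infty,+\infty]$.
\end{thm}

In particular, relative K-semistability is equivalent to the bounds $\cK\ge-\e J_T-C_\e$ for all $\e>0$.

The proof uses two estimates. A potential is determined by its unit link in $X$, and the set of invariant links does not depend on $\xi\in\ft_+$. So the functionals $\cK',J_T'$ of a second Reeb field $\xi'$ can be compared with $\cK,J_T$.

\begin{thm}\label{compare}
Fix $\xi\in\ft_+$. There is $C>0$ such that for each $\e>0$, all $\xi'$ close enough to $\xi$, and all invariant links,
\[
|J_T'-J_T|\le\e J_T,\qquad |\cK'-\cK|\le\e(\cK+CJ_T)+C .
\]
\end{thm}

This reduces Theorem \ref{threshold} to quasi-regular Reeb fields. For those we prove the following, where $E$ is the Monge--Amp\`ere energy and $H$ is the entropy.

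\begin{thm}\label{approx}
Suppose $\xi$ is a primitive lattice vector. Let $v_t\le0$ be an invariant finite energy subgeodesic ray with $E(v_t)=-t$ and $h_\infty:=\limsup H(v_t)/t<\infty$. For every $\delta>0$ there is a test configuration whose ray $\psi_t$ satisfies, for some $C$ and all $t\ge1$,
\[
v_t-C\le\psi_t\le\delta t+C,\qquad
\lim\frac{E(\psi_t)}t\le-1+\delta,\qquad
\lim\frac{H(\psi_t)}t\le h_\infty+\delta .
\]
\end{thm}

\begin{rmk}
Theorem \ref{approx} builds on several known ideas. Approximation of rays by multiplier ideals is due to Berman--Boucksom--Jonsson \cite{BBJ}, and the use of Jensen's inequality against the entropy is due to C. Li \cite{Li}. The perturbation by a small multiple of the log discrepancy is that of Darvas--Zhang \cite{DZ}. Proposition \ref{fujita} is an orbifold form of the special Fujita approximation of Trusiani \cite{Tr}, who bounds discrepancies by means of Jacobian ideals. We also use a Jacobian, but we conclude from first derivatives of multiplier ideals and the differentiability of the volume. The change of Reeb field in Section 3 is that of \cite{AC,ACL}.
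\end{rmk}

For smooth polarized varieties, the uniform conjecture was proved by Trusiani \cite{Tr}, after \cite{Li,BJ,DZ}. For Sasaki--Einstein metrics see \cite{CS2}. Necessary conditions for extremal Sasaki metrics were found in \cite{BvC,ACL,AJL}.

The closest result to Theorem \ref{main} is due to Jubert--Pan \cite{JP}. They obtain the correspondence, in terms of weighted stability, when the Reeb cone contains a \emph{regular} Reeb field. This is a strong restriction. For example, the links of $xy+z^p+w^q=0$ with $2\le p<q$ have irregular Reeb fields and no regular one, since $x$ and $y$ would both need weight one.

The appendix of Fang--Han--Xia \cite{FHX} proves that weighted uniform K-stability is equivalent to coercivity on klt varieties. It deduces existence for log-concave weights, under a hypothesis on the singularities. This overlaps with the qualitative content of Theorem \ref{threshold} for quotient orbifolds without branch divisors. General quotients do have branch divisors, and the Sasaki weights are log-convex. We do not use the results of \cite{Tr,JP,FHX}. We do use the existence theorem and the pluripotential theory of \cite{He,HL}.

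\section{Preliminary on Sasaki cones}

Let $M$ be connected of dimension $2n+1\ge3$, and let $(X,J_X)$ be its cone. After averaging, the Sasaki structure is $T$-invariant. The holomorphic $T$-eigenfunctions on $X$ span a finitely generated normal algebra $R=\bigoplus R_\alpha$, and $\operatorname{Spec}R$ is $X$ together with the vertex. The Reeb cone is
\[
\ft_+=\{\zeta:\eta(\zeta)>0\}=\{\zeta:\la\alpha,\zeta\ra>0\text{ for all nonzero weights }\alpha\text{ of }R\}.
\]
See \cite{CS} for these facts. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\zeta^\sharp=-\frac12J_X\zeta$. Thus $\zeta^\sharp\log|f|^2=\la\alpha,\zeta\ra$ for $f\in R_\alpha$.

\subsection{The energy functionals}

A \emph{$\xi$-potential} is a smooth $T$-invariant function $u$ on $X$ such that $\xi^\sharp u=1$ and $dd^cu$ is transversally positive. Its \emph{link} is $N=\{u=0\}$, which we identify with $M$ by the flow of $\xi^\sharp$. We write $u=u_0+\phi$ with $u_0=\log r^2$ and $\phi\in\cH^T$, and set
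\[
\omega_\phi=dd^cu,\qquad \Theta_u=du\wedge d^cu\wedge\omega_\phi^n,\qquad
\mu_\phi=V^{-1}d^cu\wedge\omega_\phi^n,\qquad h_\zeta=\zeta^\sharp u .
\]
The constant $V=V(\xi)$ makes $\mu_\phi$ a probability measure on $M$. The transverse Ricci form of $\omega_0$ is $\rho=-dd^c\log\Theta_{u_0}$, and $\Scal_\phi$ denotes the trace of the transverse Ricci form of $\omega_\phi$.

The $L^2$-projection of $\Scal_\phi$ to $\{h_\zeta:\zeta\in\ft\}$ is $h_\nu$, where $\nu=\nu(\xi)\in\ft$ is independent of $\phi$ \cite{BGS}. If $T$ is maximal, an extremal metric becomes $T$-invariant after an automorphism, and it then solves $\Scal_\phi=h_\nu$ \cite{BGS,vC}.

Define functionals vanishing at $\phi=0$ by
\[
dE=\int\dot\phi\,d\mu_\phi,\qquad dE_\zeta=\int\dot\phi\,h_\zeta\,d\mu_\phi,\qquad
dE_\rho=\int\dot\phi\,\tr_\phi\rho\,d\mu_\phi .
\]
The entropy and the modified $\cK$-energy are
\[
H(\phi)=\int\log\frac{\Theta_u}{\Theta_{u_0}}\,d\mu_\phi\ge0,\qquad
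\cK=H+\cN,\qquad \cN=E_\nu-E_\rho .
\]
Then $d\cK=-\int\dot\phi(\Scal_\phi-h_\nu)d\mu_\phi$.

The group $T^\C$ acts by $u_0+g\cdot\phi=g^*(u_0+\phi)$, and this includes the addition of constants. It preserves $\cK$. Moreover $E(\exp(\gamma^\sharp)\cdot\phi)-E(\phi)=\int h_\gamma\,d\mu_0$ for all $\phi$. We put
\[
J(\phi)=\sup\phi-E(\phi),\qquad
J_T(\phi)=\inf_{g\in T^\C}J(g\cdot\phi)=\inf\{-E(g\cdot\phi):g\cdot\phi\le0\}.
\]
A change of base point changes $\cK$ and $J_T$ by bounded amounts.

We shall use the standard formulas
\begin{gather}
E(\psi)-E(\phi)=\frac1{(n+1)V}\sum_{j=0}^n\int(\psi-\phi)\,\omega_\phi^j\wedge\omega_\psi^{n-j}\wedge d^cu_0,\label{Eformula}\\
\int(\psi-\phi)\,d\mu_\psi\le E(\psi)-E(\phi)\le\int(\psi-\phi)\,d\mu_\phi .\label{concave}
\end{gather}
For $\phi\le0$, the first formula and its analogue for $E_\rho$ give $|\cN(\phi)|\le C|E(\phi)|$. Hence $\cK\ge-CJ_T$.

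Finally let $I(\psi,\phi)=\int(\phi-\psi)(d\mu_\psi-d\mu_\phi)$. Let $\mathbb J(\psi,\cdot)$ be the functional vanishing at $\psi$ with variation $\int\dot\phi(\tr_\phi\omega_\psi-n)d\mu_\phi$. Then $I/(n+1)\le\mathbb J\le I$, and there is $C_0$ with
\begin{equation}\label{JI}
J(\phi)\le I(0,\phi)+C_0 .
\end{equation}

\subsection{The metric completion}

A path $\phi_t$ is a \emph{subgeodesic} if $u_0+\phi_t$ is plurisubharmonic in $(x,\tau)$, where $t=-\log|\tau|^2$. Let $\cE_1^T$ be the space of invariant finite energy potentials. We quote the following from \cite{GZ,JZ,vC,HL}; see also \cite[\S2.2, \S5.2]{He}.

\begin{prop}\label{pluri}
\begin{enumerate}
\item $(\cE_1^T,d_1)$ is the completion of $\cH^T$. Its elements are decreasing limits of elements of $\cH^T$ and have zero Lelong numbers. Convergence in $d_1$ implies convergence in $L^1$, and $d_1(\phi,\psi)=E(\psi)-E(\phi)$ if $\phi\le\psi$. The functionals $E,E_\zeta,E_\rho,I,\mathbb J$ extend continuously, and $I$ satisfies the triangle inequality up to a constant factor.
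\item $H$ is lower semicontinuous. Each $\phi\in\cE_1^T$ is a $d_1$-limit of $\phi_j\in\cH^T$ with $H(\phi_j)\to H(\phi)$. A $d_1$-bounded set with bounded entropy is precompact.
\item Any $\phi_0,\phi_1\in\cH^T$ are joined by a largest subgeodesic $\phi_t$, the $C^{1,\bar1}$ geodesic. It has constant $d_1$-speed $\int|\dot\phi_0|d\mu_{\phi_0}$. Along it $E$ is affine, and $\cK$ and $\mathbb J(\psi,\cdot)$ are convex. The initial slopes of the last two are at least their first variations at $\phi_0$ in the direction $\dot\phi_0$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{holder}
Let $\phi\le\psi\le0$ with $\phi\in\cE_1^T$ and $\psi\in\cH^T$. Put $\delta=E(\psi)-E(\phi)$. Then
\[
|\cN(\psi)-\cN(\phi)|\le C\big(\delta+\sqrt{\delta|E(\phi)|}\big).
\]
\end{lemma}

\begin{proof}
By decreasing approximation we may assume that $\phi$ is smooth. The term $E_\nu$ contributes at most $C\delta$. The term $E_\rho$ is bounded by a multiple of the sum of the integrals $\int(\psi-\phi)\omega_0\wedge S$, where $S=\omega_\phi^j\wedge\omega_\psi^{n-1-j}\wedge d^cu_0$. Write $\omega_0=\omega_\phi-dd^c\phi$. Then \eqref{Eformula} and the Cauchy--Schwarz inequality give
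\[
\int(\psi-\phi)\omega_0\wedge S\le C\delta+\int d(\psi-\phi)\wedge d^c\phi\wedge S
\le C\delta+C\sqrt\delta\Big(\int(-\phi)\,\omega_\phi\wedge S\Big)^{1/2}.
\]
Since $\phi\le\psi\le0$, integration by parts shows that replacing one factor $\omega_\psi$ by $\omega_\phi$ in the last integral costs at most a factor $2$. So that integral is at most $C|E(\phi)|$.
\end{proof}

The next construction follows \cite{CC}.

\begin{lemma}\label{ray}
If $s>\sigma(\xi)$, there is a subgeodesic ray $v_t\in\cE_1^T$ with
\[
\sup v_t=0,\qquad E(v_t)=-t,\qquad J_T(v_t)\ge t,\qquad \cK(v_t)\le st .
\]
\end{lemma}

\begin{proof}
Choose $\phi_j$ with $\cK(\phi_j)\le sJ_T(\phi_j)-j$. After acting by $T^\C$ we have $\sup\phi_j=0$ and $t_j:=J(\phi_j)\le J_T(\phi_j)+1/j$. Since $\cK\ge-CJ_T$, we have $t_j\to\infty$.

Let $v^j_t$, $0\le t\le t_j$, be the geodesic from $0$ to $\phi_j$. Then $\phi_j\le v_t^j\le0$ and $E(v^j_t)=-t$. By convexity, $\cK(v^j_t)\le st$ for large $j$. For $g\in T^\C$,
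\[
t_j-1/j\le J(g\cdot\phi_j)\le J(g\cdot v_t^j)+E(v^j_t)-E(\phi_j)=J(g\cdot v^j_t)+t_j-t .
\]
Also $H(v^j_t)\le Ct$. By Proposition \ref{pluri} and the Arzel\`a--Ascoli theorem, a subsequence converges in $d_1$, locally uniformly in $t$. It therefore converges in $L^1_{\rm loc}$ in $(x,\tau)$, and the limit is a subgeodesic. The stated properties pass to the limit, since $\cK$ is lower semicontinuous and the supremum is $L^1$-continuous on potentials.
\end{proof}

\subsection{Uniform K-stability}

A \emph{test configuration} $F$ is given by generators $f_i\in R_{\alpha_i}$ of $R$, with $\alpha_i\ne0$, together with integers $\lambda_i$. Its total space is the spectrum of
\[
\C[\tau][\tau^{-\lambda_i}f_i]=\bigoplus_\lambda\tau^{-\lambda}F^\lambda R\subset R[\tau^{\pm1}] .
\]
This does not involve $\xi$. We call $F$ \emph{saturated} if the total space is normal and the fibre over $\tau=0$ is reduced. For a lattice vector $\gamma\in\ft$, the choice $\lambda_i=\la\alpha_i,\gamma\ra$ gives the \emph{product configuration} $F_\gamma$.

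Put $w_\alpha=\sum_\lambda\lambda\dim(F^\lambda R_\alpha/F^{\lambda+1}R_\alpha)$. By \cite{CS}, as $s\to0$,
\[
\sum\dim R_\alpha\,e^{-s\la\alpha,\xi\ra}=\frac{A_0}{s^{n+1}}+\frac{A_1}{s^n}+\cdots,\qquad
\sum w_\alpha e^{-s\la\alpha,\xi\ra}=\frac{B_0}{s^{n+2}}+\frac{B_1}{s^{n+1}}+\cdots,
\]
with coefficients smooth and homogeneous in $\xi\in\ft_+$. Define
\[
S(F)=\frac{B_0}{(n+1)A_0},\qquad
\la F,\zeta\ra=\frac{-\partial_\zeta B_0}{(n+1)(n+2)A_0},\qquad
\DF(F)=\frac{2(nA_1S(F)-B_1)}{A_0}.
\]
Note that $\la F,\xi\ra=S(F)$. For $F_\gamma$ we have $B_i=-\partial_\gamma A_i$, so these invariants extend linearly to all $\gamma\in\ft$.

We shall see in Proposition \ref{slope} that $\la F_\gamma,\zeta\ra$ is an inner product on $\ft$. So there is a unique $\nu_0\in\ft$ such that
\[
\DF_T(F):=\DF(F)-\la F,\nu_0\ra
\]
vanishes on all product configurations. With $m_i=\la\alpha_i,\xi\ra$, the reduced norm is
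\[
\|F\|=\inf_{\gamma\in\ft}\Big(\max_i\frac{\lambda_i+\la\alpha_i,\gamma\ra}{m_i}-S(F)-S(F_\gamma)\Big).
\]

\begin{defn}
Let $T$ be maximal. The cone $(X,\xi)$ is \emph{uniformly K-stable relative to $T$} if $\kappa(\xi)>0$. It is \emph{uniformly K-polystable} if there is $s>0$ with $\DF(F)\ge s\|F\|$ for all $F$.
\end{defn}

The \emph{ray} of $F$ is the family of links $N_t=\{\sum e^{\lambda_it}|f_i|^2=1\}$. Its $\xi$-potentials $u_t=u_0+\phi_t$ solve
\begin{equation}\label{FS}
\sum_ie^{\lambda_it-m_iu_t}|f_i|^2=1 .
\end{equation}
Therefore $|\dot\phi_t|\le C$ and
\begin{equation}\label{max}
u_t=\max_i\frac{\log|f_i|^2+\lambda_it}{m_i}+O(1),
\end{equation}
where the error is bounded independently of $t$ and of the $\lambda_i$.

\section{The $\cK$-energy under a change of Reeb field}

At a critical point of $h_\zeta$ the field $\zeta$ is a multiple $c\,\xi$, and there $h_\zeta=c$ for every potential. So the range of $h_\zeta$ does not depend on $\phi$.

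Let $\xi'\in\ft_+$ and $\ell=h_{\xi'}$. Then $\ell$ has a positive lower bound, so each orbit of $\xi'^\sharp$ crosses $N$ exactly once. Thus $N$ is also the link of a unique $\xi'$-potential $u'$. Primes will denote the objects attached to $\xi'$, with the same base link $\{u_0=0\}$.

Along $N$ we have $du'=du/\ell$. Let $\cD=\ker du\cap\ker d^cu$. For any variation of $N$ we get, along $N$,
\begin{equation}\label{change}
\dot u'=\frac{\dot u}\ell,\quad h'_\zeta=\frac{h_\zeta}\ell,\quad
dd^cu'|_\cD=\frac{dd^cu|_\cD}{\ell},\quad \Theta_{u'}=\frac{\Theta_u}{\ell^{n+2}},\quad
V'\mu'=\frac{V\mu}{\ell^{n+1}} .
\end{equation}
Computing on the base link shows that $V$ and $\nu$ are continuous on $\ft_+$.

\begin{proof}[Proof of Theorem \ref{compare}]
Here $o(1)$ denotes a quantity which tends to zero as $\xi'\to\xi$, uniformly in $N$. Since the range of $h_{\xi'-\xi}$ is independent of $\phi$, we have $\ell=1+o(1)$.

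The condition $\phi\le0$ says that $\{u<0\}\supset\{u_0<0\}$, so it is equivalent to $\phi'\le0$. Assume it holds. Integrating \eqref{change} along the monotone path $s\phi$, $0\le s\le1$, gives $E'=(1+o(1))E$. Taking the infimum over the $T^\C$-orbit proves the first inequality.

For the second we need a variation formula. Let $g$ be a smooth $T$-invariant function on $X$. Let $\bar g$ be the $\xi^\sharp$-invariant function equal to $g$ on $N$. Then $g-\bar g=ku$, where $k=\xi^\sharp g$ on $N$. Hence $\tr dd^c\bar g=\tr(dd^cg|_\cD)-n\,\xi^\sharp g$ on $N$. The link moves with velocity $-\dot u\,\xi^\sharp$, so integration by parts gives
\begin{equation}\label{variation}
d\int_Ng\,d\mu=\int_N\dot u\,\big(\tr(dd^cg|_\cD)-(n+1)\xi^\sharp g\big)\,d\mu .
\end{equation}

Now take $g=\log(\Theta_{u_0}/\Theta_{u_0'})$. Then $dd^cg=\rho'-\rho$. Moreover $\xi'^\sharp g$ is the divergence of $\xi'^\sharp$ with respect to $\Theta_{u_0}$. This is a function on $M$, independent of $N$, linear in $\xi'$, and zero for $\xi'=\xi$. So it is $o(1)$. By \eqref{change},
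\[
\cK'=\int_N\Big(\log\frac{\Theta_u}{\Theta_{u_0}}-(n+2)\log\ell\Big)d\mu'+Q,
\qquad Q:=\int_Ng\,d\mu'+\cN' .
\]
Since $\mu'=(1+o(1))\mu$ and $\int|\log(\Theta_u/\Theta_{u_0})|\,d\mu\le H+1$, the first integral is $H+o(1)(H+1)$.

Apply \eqref{variation} for $\xi'$. The terms containing $\rho'$ cancel, and we obtain
\[
dQ=\int_N\dot u'\big(h'_{\nu'}-\tr'(\rho|_\cD)-(n+1)\xi'^\sharp g\big)d\mu'
=d\cN+\int\dot\phi\,\big(o(1)+o(1)\tr_\phi\rho\big)d\mu_\phi .
\]
Integrate along $s\phi$, using $-C\omega_0\le\rho\le C\omega_0$ and \eqref{Eformula}. This gives $|Q-\cN|\le o(1)|E|+C$. As $H\le\cK+C|E|$, we conclude that
\[
|\cK'-\cK|\le o(1)(\cK+C|E|)+C\qquad\text{whenever }\phi\le0 .
\]
Both $\cK$ and $\cK'$ are $T^\C$-invariant. Taking the infimum of $|E|$ over the translates with $g\cdot\phi\le0$ replaces $|E|$ by $J_T$.
\end{proof}

\section{Slopes along test configurations}

\subsection{Quasi-regular Reeb fields}

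Let $\xi$ be a primitive lattice vector. Then $Z=[X/\C^*]$ is a projective orbifold with an ample orbifold line bundle $L$. The space $H^0(Z,mL)$ is the part $R_m$ of $R$ of degree $m$, and $V=L^n$. The stabilizers are cyclic and act faithfully on the fibres of $L$. Intersection numbers, volumes and ampleness refer to the associated $\Q$-Cartier divisors on coarse spaces.

A \emph{model} is an orbifold $\cZ=[\mathcal X/\C^*]$. Here $\mathcal X\to X\times\PP^1$ is a composition of $T^\C\times\C^*$-equivariant blow-ups with smooth centres over $\tau=0$, and the central fibre $\cZ_0$ has simple normal crossing support. By functorial resolution \cite{Ko}, every invariant ideal cosupported over $\tau=0$ becomes principal on some model. Divisors are identified with their pullbacks.

A \emph{vertical} divisor is a $\Q$-divisor supported in $\cZ_0$. An example is the log discrepancy divisor
\[
\Lambda_\cZ=K_\cZ+\cZ_{0,\rm red}-(K_{Z\times\PP^1}+Z\times\{0\}).
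\]
It is effective and exceptional over $Z\times\PP^1$. If $\cZ'$ dominates $\cZ$, then $\Lambda_{\cZ'}-\Lambda_\cZ$ is exceptional over $\cZ$ and is at most $K_{\cZ'/\cZ}$.

For a vertical divisor $D$, locally equal to $\sum a_i\{z_i=0\}$, let $G_D$ be a function which is locally $-\sum a_i\log|z_i|^2+O(1)$. Thus $G_{\cZ_0}=t+O(1)$. We call $D$ \emph{semiample} if $\cL=L+D$ is semiample over $\PP^1$. In that case we put
\[
\bE(D)=\frac{\cL^{n+1}}{(n+1)V},\qquad \bH(D)=\frac{\Lambda_\cZ\cdot\cL^n}V .
\]
These numbers do not change on higher models.

Given $F$, principalize the fractional ideal generated by the $(\tau^{-\lambda_i}f_i)^{p/m_i}$, for $p$ divisible. By \eqref{max} this gives a semiample $D$ with $\phi_t=G_D+O(1)$. Conversely, let $D$ be semiample. The $\C[\tau]$-algebra $\bigoplus_mH^0(\cZ|_\C,\lfloor m\cL\rfloor)$ is finitely generated, and homogeneous generators define a test configuration with divisor $D$.

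The next lemma is the orbifold version of the slope formulas in \cite{BHJ}.

\begin{lemma}\label{orbslope}
Let $F$ have ray $\phi_t$ and divisor $D$. After division by $t$, the functions $E(\phi_t)$, $E_\rho(\phi_t)$ and $H(\phi_t)$ tend to $\bE(D)$, $-K_Z\cdot\cL^n/V$ and $\bH(D)$. For any vertical $\Gamma$,
\begin{equation}\label{green}
\frac1t\int G_\Gamma\,d\mu_{\phi_t}\to\frac{\Gamma\cdot\cL^n}V,\qquad
\frac1t\int G_\Gamma\,d\mu_0\to\frac{\Gamma\cdot L^n}V .
\end{equation}
Moreover
\begin{equation}\label{logvol}
\int e^{G_{\Lambda_\cZ}}d\mu_0=O(t^n).
\end{equation}
\end{lemma}

\begin{proof}
Replace each local equation $z_i$ of a component of $\cZ_0$ by a root of fixed order, so that $D$ becomes integral. This adds orbifold structure along $\cZ_0$, but changes neither $\Lambda_\cZ$ nor the intersection numbers. The $\tau^{-\lambda_i}f_i$ are now sections of $m_i\cL$ without common zeros. By \eqref{FS} and the implicit function theorem, $u_t$ is a smooth metric on $\cL$ near $\cZ_0$.

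Write $\cZ_0=\sum b_i\Gamma_i$ and $\Gamma=\sum a_i\Gamma_i$. The function $G_\Gamma/t$ is bounded, and it tends to $a_i/b_i$ near general points of $\Gamma_i$. The fibres $\cZ_\tau$ converge as currents to $\sum b_i[\Gamma_i]$. Hence $t^{-1}\int_{\cZ_\tau}G_\Gamma\,\Omega\to\int_\Gamma\Omega$ for every smooth $(n,n)$-form $\Omega$. This gives \eqref{green}. Applied to \eqref{Eformula} and its analogue for $E_\rho$, it gives the first two slopes.

Divide a volume form with logarithmic poles along $\cZ_{0,\rm red}$ by $\sqrt{-1}\,d\tau\wedge d\bar\tau/|\tau|^2$. We get measures $\varpi_t$ on the fibres with $\log(\varpi_t/\mu_0)=G_{\Lambda_\cZ}+O(1)$. In coordinates with $\tau=\prod z_i^{b_i}$, the mass of $\varpi_t$ is $O(t^n)$, which is \eqref{logvol}. Smooth forms are bounded in a logarithmic frame, so $\mu_{\phi_t}\le C\varpi_t$. With Jensen's inequality this gives $\int\log(\mu_{\phi_t}/\varpi_t)\,d\mu_{\phi_t}=O(\log t)$. The slope of $H$ now follows from \eqref{green}.
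\end{proof}

\begin{lemma}\label{RR}
We have $A_0=V$. If $F$ is saturated, then $B_0=\cL^{n+1}$ and $-2B_1=(\Lambda_\cZ+K_Z)\cdot\cL^n$.
\end{lemma}

\begin{proof}
Let $W\to\PP^1$ be the normal variety on which $\cL$ descends to a relatively ample $\Q$-divisor. By normality, the algebra of $F$ is $\bigoplus_mH^0(W|_\C,\lfloor m\cL\rfloor)$.

Suppose a component of $W_0$ has multiplicity $b$, and its coefficient in $\cL$ has denominator $q$. Then $\tau$ vanishes to order $bq$ along the corresponding divisor of the total space of $F$ \cite{Dz}. So $b=q=1$. The denominators $q$ of the horizontal components define the branch divisor $\Delta=\sum(1-1/q)\Gamma$. It follows that $\Lambda_\cZ+K_Z$ pushes forward to $K_{W/\PP^1}+\Delta$.

Put $d_m=\dim R_m$, and let $w_m$ be the total weight on $R_m$. For a large integer $c$, the divisor $\cL_c=\cL+cW_\infty$ is ample and $h^0(W,\lfloor m\cL_c\rfloor)=w_m+(cm+1)d_m$. Riemann--Roch on a normal variety gives
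\[
h^0(W,\lfloor m\cL_c\rfloor)=\frac{m^{n+1}}{(n+1)!}\cL_c^{n+1}
-\frac{m^n}{n!}\Big(\frac{K_W}2+\{m\cL_c\}\Big)\cdot\cL_c^n+O(m^{n-1}).
\]
The fractional part $\{m\cL_c\}$ is periodic in $m$ with mean $\Delta/2$. The same formula on the general fibre computes $d_m$, and shows $A_0=V$. Subtracting, we get
\[
w_m=\frac{m^{n+1}}{(n+1)!}\cL^{n+1}
-\frac{m^n}{2\,n!}\big((K_{W/\PP^1}+\Delta)\cdot\cL^n+\pi_m\big)+O(m^{n-1}),
\]
where $\pi_m$ is periodic with mean zero. Now sum against $e^{-sm}$. The term $\pi_m$ contributes no pole at $s=0$.
\end{proof}

\subsection{Arbitrary Reeb fields}

Let $F^{(d)}$ be the normalization of the configuration $(f_i,d\lambda_i)$. It is saturated when $d$ is sufficiently divisible. Indeed, after such a base change the central fibre of the normalization is generically reduced, and it has no embedded components. By integral dependence, the ray of $F^{(d)}$ is $\phi_{dt}+O(1)$. Since normalization is finite,
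\[
0\le w_\alpha(F^{(d)})-d\,w_\alpha(F)\le C\dim R_\alpha .
\]
Hence, for every $\xi\in\ft_+$,
\begin{equation}\label{basechange}
B_0(F^{(d)})=dB_0(F),\qquad B_1(F^{(d)})\ge dB_1(F).
\end{equation}

\begin{prop}\label{slope}
Let $\xi\in\ft_+$, let $F$ have ray $\phi_t$, and let $F^{(d)}$ be saturated. Then
\[
\frac{E_\zeta(\phi_t)}t\to\la F,\zeta\ra,\qquad
\frac{J_T(\phi_t)}t\to\|F\|,\qquad
\frac{\cK(\phi_t)}t\to\cK^\infty(F):=\frac{\DF_T(F^{(d)})}d\le\DF_T(F).
\]
Moreover $\la F_\gamma,\zeta\ra=\int h_\gamma h_\zeta\,d\mu_0$, and $\nu_0=0$ if and only if $h_\nu$ is constant.
\end{prop}

\begin{proof}
Scaling $\xi$ by $c$ leaves $\cK$ unchanged and divides $E$ and $J_T$ by $c$. So Lemmas \ref{orbslope} and \ref{RR} apply to all rational $\xi$. By continuity, $V=A_0$ on $\ft_+$.

By \eqref{change},
\[
\frac d{dt}\big(V'E'(N_t)\big)=V\int\dot\phi_t\,h_{\xi'}^{-n-2}\,d\mu_{\phi_t}.
\]
Thus the functions $\xi'\mapsto V'(E'(N_t)-E'(N_0))/t$ are locally bounded in $C^2$, uniformly in $t$. At rational points they converge to $B_0/(n+1)$. So they converge to it in $C^1$. Their derivative at $\xi$ in the direction $\zeta$ is $-(n+2)V(E_\zeta(\phi_t)-E_\zeta(\phi_0))/t$. This proves the first limit.

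The ray of $F_\gamma$ is an orbit of $\exp(t\gamma^\sharp)$, with velocity $h_\gamma$. Along it $\int h_\gamma h_\zeta\,d\mu$ is constant, and this integral is independent of the potential \cite{BGS}. Hence $\la F_\gamma,\zeta\ra=\int h_\gamma h_\zeta\,d\mu_0$. In particular $S(F_\gamma)=\int h_\gamma\,d\mu_0$.

Acting by $\exp(t\gamma^\sharp)$ replaces $\lambda_i$ by $\lambda_i+\la\alpha_i,\gamma\ra$ in \eqref{FS}. By \eqref{max},
\[
J(\exp(t\gamma^\sharp)\cdot\phi_t)=t\max_i\frac{\lambda_i+\la\alpha_i,\gamma\ra}{m_i}-E(\phi_t)-tS(F_\gamma)+O(1),
\]
uniformly in $\gamma\in\ft$. This proves the second limit.

For rational $\xi$, the configurations $(f_i,d\lambda_i)$ and $F^{(d)}$ have the same divisor. The two lemmas therefore give
\begin{equation}\label{Kslope}
\lim\frac{\cK(\phi_t)}t=-\frac{2B_1(F^{(d)})}{dA_0}+\la F,\nu\ra .
\end{equation}
The right side is continuous in $\xi$. Apply Theorem \ref{compare} with rational $\xi'\to\xi$. Since $J_T(\phi_t)=O(t)$, we find that \eqref{Kslope} holds for every $\xi$.

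Put $\underline R=2nA_1/A_0$. The right side of \eqref{Kslope} equals $d^{-1}\DF(F^{(d)})-\la F,\underline R\xi-\nu\ra$. It vanishes on product configurations, because $\cK$ is $T^\C$-invariant. Hence $\nu_0=\underline R\xi-\nu$, which proves the third limit. The inequality follows from \eqref{basechange}.

Finally, Euler's identity gives $\DF(F_\xi)=0$, that is, $\int h_{\nu_0}d\mu_0=0$. Since $h_{\nu_0}=\underline R-h_\nu$, the last assertion follows.
\end{proof}

\section{Approximation with control of the entropy}

Throughout this section $\xi$ is a primitive lattice vector. Fix $q$ such that $qL$ is base point free.

\subsection{Multiplier ideals}

Let $\cI(w)$ be the ideal of germs $f$ with $|f|^2e^{-w}$ locally integrable in orbifold charts. If $w$ is plurisubharmonic, $\cI(w)$ is coherent. The Ohsawa--Takegoshi theorem gives Demailly's inequality \cite{De}:
\begin{equation}\label{demailly}
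w\le\log\sum|g_j|^2+O(1)\quad\text{for local generators $g_j$ of }\cI(w).
\end{equation}

We work on a model or on $Z\times\DD$. For a line bundle $\cG$, call an ideal \emph{$\cG$-generated} if it is generated by global sections of the bundles $\cG-iL$, $i\ge0$. If such an ideal becomes $\mathcal O(-\Xi)$ on a higher model, then $\cG-\Xi$ is semiample (over $\DD$ in the second case). To see this, multiply the $q$-th power of each generator by the sections of $iqL$.

\begin{lemma}\label{generation}
Let $\cA$ be a sufficiently large multiple of an ample bundle. For every line bundle $\cG$ with a plurisubharmonic weight $w$, the ideal $\cI(w)$ is $(\cG+\cA)$-generated.
\end{lemma}

\begin{proof}
Let $\pi$ be the map to the coarse space, and let $\mathcal O(1)$ be very ample there. Choose $\cA$ so that $\cA-iL-K-\mathcal O(j)$ is ample for $0\le i<q$ and $0\le j\le n+1$. Here $K$ is the orbifold canonical bundle.

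Nadel's vanishing theorem holds on weakly pseudoconvex K\"ahler orbifolds, by the usual $L^2$ proof \cite{De,DK}. It shows that $\pi_*((\cG+\cA-iL)\otimes\cI(w))$ is $0$-regular (over $\DD$ in the second case). Hence this sheaf is globally generated.

In a chart, $\cI(w)$ is generated by eigenfunctions of the stabilizer. The stabilizer is cyclic of order dividing $q$ and acts faithfully on $L$. So each eigenfunction is an invariant local section of $\cG+\cA-iL$ for some $0\le i<q$.
\end{proof}

\subsection{Estimate of the discrepancies}

We recall the following from \cite{BFJ}. On a projective variety of dimension $n+1$, the volume is $C^1$ on the big cone. Its differential at $\cB$ is $(n+1)\la\cB^n\ra$, so that $\la\cB^n\ra\cdot\cB=\vol\cB$. For ample $\cA$, the numbers $\vol\cB$ and $\la\cB^n\ra\cdot\cA$ are the suprema of $P^{n+1}$ and $P^n\cdot\cA$, over nef $P\le\cB$ on birational models. Here $P\le\cB$ means that $\cB-P$ is effective. Both suprema are limits along the divisors $Q_p=\cB-\frac1p\operatorname{Fix}|p\cB|$, as $p$ becomes more divisible. Intersection numbers of nef divisors are monotone for this order.

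\begin{prop}\label{fujita}
Let $D$ be semiample on $\cZ$, and put $\Lambda=\Lambda_\cZ$. Let $\beta$ be a positive integer and $\delta>0$. Then there is a semiample $D'$ on a higher model with
\[
D\le D'\le D+\Lambda/\beta+\delta\cZ_0,\qquad
\bH(D')\le\beta\big(\bE(D')-\bE(D)\big)+\delta .
\]
\end{prop}

\begin{proof}
Adding a multiple of $\cZ_0$ to $D$ and $D'$, we may assume that $\cL=L+D$ is semiample and big on $\cZ$. Then $\cB=\cL+\Lambda/\beta$ is big, and $\operatorname{Fix}|p\cB|\le p\Lambda/\beta$ for divisible $p$. Fix an ample bundle $\cA=aL+\cA_v$, with $\cA_v$ vertical, as in Lemma \ref{generation}.

Let $m$ be divisible and put $\e=1/m$. Let $\fa$ be the asymptotic multiplier ideal of $m\cB$. This is the largest of the ideals $\cI(\frac mp\log\sum|s_j|^2)$, where $(s_j)$ is a basis of $H^0(p\cB)$. It is invariant, cosupported in $\cZ_0$, and $(m\cB+\cA)$-generated. Let $\fa'$ be generated by $\fa$ and the first derivatives of its local sections. Choose a model $\cZ'$ on which $\fa=\mathcal O(-\Xi)$ and $\fa'=\mathcal O(-\Xi')$. Then
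\[
P=\cB+\e\cA-\e\Xi
\]
is semiample. By \eqref{demailly} we have $\e\Xi\le\frac1p\operatorname{Fix}|p\cB|$ for all divisible $p$. Therefore
\begin{equation}\label{sandwich}
0\le\e\Xi\le\Lambda/\beta,\qquad Q_p+\e\cA\le P\le\cB+\e\cA .
\end{equation}
All limits below are as $m\to\infty$.

\smallskip
\emph{Step 1: $\e\Xi\cdot P^n\to0$.}
By \eqref{sandwich}, $P^{n+1}$ lies between $\vol\cB$ and $\vol(\cB+\e\cA)$. Likewise, for ample $\cA_1$ on $\cZ$, the number $P^n\cdot\cA_1$ lies between $\la\cB^n\ra\cdot\cA_1$ and $\la(\cB+\e\cA)^n\ra\cdot\cA_1$. So $P^{n+1}\to\vol\cB$, and $P^n\cdot\cA_1\to\la\cB^n\ra\cdot\cA_1$. By linearity the second limit holds for every class on $\cZ$. Hence
\[
\e\Xi\cdot P^n=(\cB+\e\cA)\cdot P^n-P^{n+1}\to\la\cB^n\ra\cdot\cB-\vol\cB=0 .
\]

\smallskip
\emph{Step 2: $(\Xi-\Xi')\cdot P^n\to0$.}
By Serre's theorems on the coarse space, there is an ample, base point free $\cA'$ with two properties. First, $H^1(\cZ,\cA'-jL)=0$ for $0\le j<q$. Second, the tangent bundle $T_\cZ$ is generated by the sections $\theta$ of the bundles $T_\cZ\otimes(\cA'-jL)$, $0\le j<q$. This $\cA'$ is independent of $m$.

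For any line bundle $\cG$, the first order differential operators on $\cG$ form an extension of $T_\cZ$ by $\mathcal O$. The vanishing of $H^1$ therefore lifts each $\theta$ to an operator $\cG\to\cG+\cA'-jL$ with symbol $\theta$. Apply these operators to the generators of $\fa$, and also multiply the generators by the sections of $\cA'$. The resulting sections generate $\fa'$. So $\fa'$ is $(m\cB+\cA'')$-generated, where $\cA''=\cA+\cA'$. Thus
\[
P'=\cB+\e\cA''-\e\Xi'=P+\e\cA'+\e(\Xi-\Xi')
\]
is nef. As $\Xi-\Xi'$ is effective, monotonicity and \eqref{sandwich} give
\begin{align*}
\e(\Xi-\Xi')\cdot P^n&\le P'^{\,n+1}-(P+\e\cA')^{n+1}\\
&\le\vol(\cB+\e\cA'')-Q_p^{n+1}-(n+1)\e\,Q_p^n\cdot\cA'' .
\end{align*}
Letting $p\to\infty$ with $m$ fixed, the right side becomes
\[
\vol(\cB+\e\cA'')-\vol\cB-(n+1)\e\la\cB^n\ra\cdot\cA'' .
\]
This is $o(\e)$, since the volume is differentiable.

\smallskip
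\emph{Step 3: $K_{\cZ'/\cZ}\cdot P^n\to0$.}
Let $\Gamma\subset\cZ'$ be a prime divisor, exceptional over $\cZ$, with $\Gamma\cdot P^n>0$. Since $P$ is pulled back from the blow-up of $\fa$, the divisor $\Gamma$ maps generically finitely to that blow-up. In particular $e=\ord_\Gamma\Xi$ is positive.

Work in a chart with coordinates $z_k$. Take generators $g_j$ of $\fa$ with $\ord_\Gamma g_0=e$. Among the $z_k$ and the ratios $g_j/g_0$, there are $n$ functions with independent differentials along $\Gamma$. Say they are $g_1/g_0,\dots,g_{c-1}/g_0$ and $z_c,\dots,z_n$, where $c\le n+1$. The form
\[
dg_0\wedge\dots\wedge dg_{c-1}\wedge dz_c\wedge\dots\wedge dz_n
=g_0^c\,\frac{dg_0}{g_0}\wedge d\frac{g_1}{g_0}\wedge\dots\wedge d\frac{g_{c-1}}{g_0}\wedge dz_c\wedge\dots\wedge dz_n
\]
vanishes to order exactly $ce-1$ along $\Gamma$. It is also the product of an element of $(\fa')^c$ and a local generator of $K_\cZ$. Hence
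\[
\ord_\Gamma K_{\cZ'/\cZ}+c\ord_\Gamma\Xi'\le ce-1 .
\]
Summing over $\Gamma$ gives $0\le K_{\cZ'/\cZ}\cdot P^n\le(n+1)(\Xi-\Xi')\cdot P^n$. Now use Step 2.

\smallskip
\emph{Step 4.}
Define $D'$ by $\cL'=L+D'=P/(1+a\e)$. By \eqref{sandwich},
\[
D'-D=\Lambda/\beta-\e\Xi+O(\e),
\]
where $O(\e)$ denotes a vertical divisor between $-C\e\cZ_0$ and $C\e\cZ_0$. Steps 1 and 3 give
\[
V\bH(D')\le(\Lambda+K_{\cZ'/\cZ})\cdot\cL'^n=\beta(D'-D)\cdot\cL'^n+o(1).
\]
Taking slopes in \eqref{concave} and using \eqref{green}, we have $(D'-D)\cdot\cL'^n\le V(\bE(D')-\bE(D))$. Finally add $C\e\cZ_0$ to $D'$. This does not change $\bH(D')$, and it increases $\bE(D')$. For large $m$ all the required inequalities hold.
\end{proof}

\subsection{Approximation of rays}

\begin{proof}[Proof of Theorem \ref{approx}]
Regard $v$ as a function on $Z\times\DD^*$. It is bounded above, so it extends quasi-plurisubharmonically to $Z\times\DD$. Let $\cA=k_0L$ be as in Lemma \ref{generation}. For a large integer $\beta$, put
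\[
k=\beta^2,\qquad \theta=\frac k{k+k_0},\qquad \fa=\cI(kv).
\]

Each $v_t$ has zero Lelong numbers, so $e^{-kv_t}$ is integrable by Skoda's theorem. Also $v_t$ decreases in $t$, being convex in $t$ and bounded above. Hence $\fa$ is trivial away from $\tau=0$. It is invariant under $T\times S^1$, so it extends to an invariant algebraic ideal on $Z\times\PP^1$.

Write $\fa=\mathcal O(-\Xi)$ on a model $\cZ$. By Lemma \ref{generation}, $D=-\Xi/(k+k_0)$ is semiample. By \eqref{demailly} and the definition of $\fa$,
\begin{equation}\label{firstapprox}
v\le\theta v\le G_D+O(1),\qquad
\int_1^\infty e^{-t}\int e^{(k+k_0)(G_D-\theta v_t)}\,d\mu_0\,dt<\infty .
\end{equation}
In particular $\bE(D)\ge-1$.

Let $D'$ be given by Proposition \ref{fujita}, with error $\beta^{-2}$. Let $\psi_t$ be the ray of a test configuration with divisor $D'$. Then $\psi_t\ge v_t-C$. Since $D\le0$ and $\Lambda_\cZ\cdot L^n=0$, we have $D'\cdot L^n\le\beta^{-2}V$. Now $\sup\psi_t\le\int\psi_t\,d\mu_0+C$, and $\sup\psi_t$ is linear in $t$ up to $O(1)$ by \eqref{max}. So \eqref{green} gives $\psi_t\le\beta^{-2}t+C$.

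The upper bound for $D'$ and \eqref{logvol} give
\[
\int e^{\beta(\psi_t-G_D)}d\mu_0\le Ct^ne^{t/\beta}.
\]
By \eqref{firstapprox}, there is a sequence $t\to\infty$ along which $\int e^{(k+k_0)(G_D-\theta v_t)}d\mu_0\le e^t$. Define $b$ by $1/b=1/\beta+1/(k+k_0)$. Along this sequence, H\"older's inequality gives
\[
\frac1b\log\int e^{b(\psi_t-\theta v_t)}d\mu_0\le\frac{2t}{\beta^2}+o(t).
\]
We combine this with \eqref{concave}, Jensen's inequality, and the bound $\int(-v_t)\,d\mu_{v_t}\le(n+1)t$ from \eqref{Eformula}:
\begin{align*}
E(\psi_t)-E(v_t)&\le\int(\psi_t-\theta v_t)\,d\mu_{v_t}+(1-\theta)(n+1)t\\
&\le\frac{H(v_t)}b+\frac{2+(n+1)k_0}{\beta^2}\,t+o(t).
\end{align*}
Therefore $\bE(D')+1\le h_\infty/\beta+C_1/\beta^2$, with $C_1$ independent of $\beta$. Proposition \ref{fujita} now yields
\[
\bH(D')\le\beta(\bE(D')+1)+\beta^{-2}\le h_\infty+(C_1+1)/\beta .
\]
By Lemma \ref{orbslope}, the theorem follows on taking $\beta$ large.
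\end{proof}

\section{Existence and stability}

\subsection{Equality of the thresholds}

\begin{proof}[Proof of Theorem \ref{threshold}]
We have $\|F^{(d)}\|=d\|F\|$. So Proposition \ref{slope} shows that
\[
\kappa(\xi)=\sup\{s:\cK^\infty(F)\ge s\|F\|\text{ for all }F\}\ge\sigma(\xi)>-\infty .
\]
By Theorem \ref{compare},
\[
(1-\e)\cK-\e CJ_T-C\le\cK'\le(1+\e)\cK+\e CJ_T+C,\qquad |J_T'-J_T|\le\e J_T .
\]
Hence $\sigma$ is continuous. Taking slopes gives the same inequalities for $\cK^\infty$ and $\|\cdot\|$, without additive constants. So $\kappa$ is continuous too. Both functions are homogeneous of degree one in $\xi$. It remains to prove $\kappa\le\sigma$ when $\xi$ is a primitive lattice vector.

Let $s>\sigma(\xi)$, and let $v_t$ be the ray of Lemma \ref{ray}. Then $H(v_t)\le Ct$. For $0<\delta<1$, let $F$ and $\psi_t$ be given by Theorem \ref{approx}. The functional $\cN$ is unchanged by adding constants. So Lemma \ref{holder}, applied to $v_t-\delta t-2C\le\psi_t-\delta t-C\le0$, gives
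\[
|\cN(\psi_t)-\cN(v_t)|\le C_2\sqrt\delta\,t+o(t),
\]
with $C_2$ independent of $\delta$. Let $t\to\infty$ along a sequence with $H(v_t)/t\to h_\infty$. We obtain
\[
\cK^\infty(F)\le s+\delta+C_2\sqrt\delta .
\]
Since $\psi_t\ge v_t-C$, we also have
\[
t-\big(E(\psi_t)-E(v_t)\big)-C\le J_T(\psi_t)\le J(\psi_t)\le(1+\delta)t+2C .
\]
Thus $1-\delta\le\|F\|\le1+\delta$. Letting $\delta\to0$ gives $\kappa(\xi)\le s$.
\end{proof}

\subsection{Stability implies existence}

From now on $T$ is maximal. Let $K\supset T$ be a maximal compact group of automorphisms. Let $G\supset T^\C$ be the connected group of Hamiltonian transverse automorphisms preserving the extremal field. We use the existence theorem \cite[Theorem 1]{He}, \cite[Theorem 5.1]{HL}: \emph{if $\cK$ is $G$-invariant and, on $K$-invariant potentials, bounded below and proper for the distance $d_1$ modulo $G$, then an extremal metric exists.}

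Suppose $\kappa(\xi)>0$. By Theorem \ref{threshold}, $\cK\ge sJ_T-C$ on $\cH^T$ for some $s>0$. We have $d_1(0,\phi-E(\phi))\le2J(\phi)$, and $K$-invariant potentials are $T$-invariant. This gives the lower bound and the properness.

The derivative of $\cK$ along $G$ is the modified Futaki invariant, a $T$-invariant linear form on the Lie algebra of $G$. It is determined by its values on fields commuting with $T$. The flow of such a field preserves $\cH^T$, and $\cK$ is affine and bounded below along it. So these values vanish, and $\cK$ is $G$-invariant. Hence an extremal metric exists.

\subsection{Existence implies stability}

We need coercivity modulo $T^\C$ on all $T$-invariant potentials. We obtain it by the perturbation argument of \cite{BB,BDL}, used for weighted metrics on manifolds in \cite{AJL}.

\begin{prop}\label{converse}
If an extremal metric exists, then $\sigma(\xi)>0$.
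\end{prop}

\begin{proof}
Take a $T$-invariant extremal metric as base point. Then $\cK\ge0$ by Proposition \ref{pluri}. Suppose $\sigma(\xi)\le0$. Apply Lemma \ref{ray} with $s=1/j$ at the time $t=C_0+1$, where $C_0$ is the constant in \eqref{JI}. By compactness we obtain $v\in\cE_1^T$ with
\[
\cK(v)\le0,\qquad J_T(v)\ge C_0+1 .
\]
Choose $v_j\in\cH^T$ converging to $v$ in $d_1$, and put $\mathbb J_j=\mathbb J(v_j,\cdot)$.

The path $\exp(t\gamma^\sharp)\cdot0$ is convex in $t$. Hence $J(\exp(\gamma^\sharp)\cdot0)\ge\max h_\gamma-\int h_\gamma\,d\mu_0$, and the right side is proper on $\ft/\R\xi$. So $\mathbb J_j$ attains its minimum on the orbit $T^\C\cdot0$, at some $w_j=g_j\cdot0$. At this point $\tr_{w_j}\omega_{v_j}-n$ is orthogonal to all $h_\zeta$.

The linearization of $h_\nu-\Scal_\phi$ at the extremal potential $w_j$ is the Lichnerowicz operator. It is self-adjoint and transversally elliptic. As $T$ is maximal, its kernel on invariant functions is $\{h_\zeta\}$. We can therefore find a smooth invariant function $f$ which it maps to $n-\tr_{w_j}\omega_{v_j}$.

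For small $\lambda>0$, the first variation of $\cK+\lambda\mathbb J_j$ at $w_j+\lambda f$ then has density $O(\lambda^2)$ in $C^0$. By Proposition \ref{pluri}(3),
\[
(\cK+\lambda\mathbb J_j)(\psi)\ge(\cK+\lambda\mathbb J_j)(w_j+\lambda f)-C_j\lambda^2d_1(w_j+\lambda f,\psi)
\]
for all $\psi\in\cH^T$. By Proposition \ref{pluri}(2) this also holds for $\psi=v$. Use $\cK(v)\le0\le\cK(w_j+\lambda f)$, divide by $\lambda$, and let $\lambda\to0$. We get $\mathbb J_j(w_j)\le\mathbb J_j(v)$.

Thus $I(v_j,w_j)\le(n+1)I(v_j,v)\to0$, and so $I(w_j,v)\to0$. By \eqref{JI},
\[
J_T(v)\le J(g_j^{-1}\cdot v)\le I(w_j,v)+C_0\to C_0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Section 6.2, Proposition \ref{converse} and Theorem \ref{threshold}.

For (2), a cscs metric exists exactly when an extremal metric exists and $h_\nu$ is constant. By (1) and Proposition \ref{slope}, this means that $\kappa(\xi)>0$ and $\nu_0=0$. These two conditions imply uniform K-polystability, since then $\DF=\DF_T$. Conversely, uniform K-polystability gives $\DF(F_{\pm\gamma})\ge0$ for all lattice vectors $\gamma$. Hence $\nu_0=0$, and then $\kappa(\xi)>0$.
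\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AC} V. Apostolov, D. Calderbank, \emph{The CR geometry of weighted extremal K\"ahler and Sasaki metrics}, Math. Ann. 379 (2021).
\bibitem{ACL} V. Apostolov, D. Calderbank, E. Legendre, \emph{Weighted K-stability of polarized varieties and extremality of Sasaki manifolds}, arXiv:2012.08628.
\bibitem{AJL} V. Apostolov, S. Jubert, A. Lahdili, \emph{Weighted K-stability and coercivity with applications to extremal K\"ahler and Sasaki metrics}, arXiv:2104.09709.
\bibitem{BB} R. Berman, B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem{BBJ} R. Berman, S. Boucksom, M. Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).
\bibitem{BDL} R. Berman, T. Darvas, C. H. Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
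\bibitem{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).
\bibitem{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J. Eur. Math. Soc. 21 (2019).
\bibitem{BJ} S. Boucksom, M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.
\bibitem{BGS} C. Boyer, K. Galicki, S. Simanca, \emph{Canonical Sasakian metrics}, Comm. Math. Phys. 279 (2008).
\bibitem{BvC} C. Boyer, C. van Coevering, \emph{Relative K-stability and extremal Sasaki metrics}, arXiv:1608.06184.
\bibitem{CC} X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics I, II}, J. Amer. Math. Soc. 34 (2021).
\bibitem{CS} T. Collins, G. Sz\'ekelyhidi, \emph{K-semistability for irregular Sasakian manifolds}, J. Differential Geom. 109 (2018).
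\bibitem{CS2} T. Collins, G. Sz\'ekelyhidi, \emph{Sasaki--Einstein metrics and K-stability}, Geom. Topol. 23 (2019).
\bibitem{DZ} T. Darvas, K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, arXiv:2509.15173.
\bibitem{De} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.
\bibitem{DK} J.-P. Demailly, J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 34 (2001).
\bibitem{Dz} M. Demazure, \emph{Anneaux gradu\'es normaux}, Travaux en Cours 37, Hermann, 1988.
\bibitem{FHX} Y. Fang, J. Han, M. Xia, \emph{The envelope property for unibranch projective varieties (with an appendix on the singular Yau--Tian--Donaldson conjecture)}, arXiv:2611.26301.
\bibitem{GZ} P. Guan, X. Zhang, \emph{Regularity of the geodesic equation in the space of Sasakian metrics}, Adv. Math. 230 (2012).
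\bibitem{He} W. He, \emph{Scalar curvature and properness on Sasaki manifolds}, arXiv:1802.03841.
\bibitem{HL} W. He, J. Li, \emph{Geometric pluripotential theory on Sasaki manifolds}, arXiv:1803.00687.
\bibitem{JZ} X. Jin, X. Zhang, \emph{Uniqueness of constant scalar curvature Sasakian metrics}, arXiv:1509.06522.
\bibitem{JP} S. Jubert, C.-M. Pan, \emph{Extremal Sasaki manifolds and weighted K-stability}, arXiv:2610.10216.
\bibitem{Ko} J. Koll\'ar, \emph{Lectures on resolution of singularities}, Princeton University Press, 2007.
\bibitem{Li} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{Liu} J. Liu, \emph{Disproof of the Yau--Tian--Donaldson conjecture}, arXiv:2608.19301.
\bibitem{Tr} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, with an appendix by S. Boucksom, arXiv:2605.30063.
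\bibitem{vC} C. van Coevering, \emph{Monge--Amp\`ere operators, energy functionals, and uniqueness of Sasaki-extremal metrics}, arXiv:1511.09167.
\end{thebibliography}

\end{document}
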